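# Asymptotic completeness and scattering rules in ferromagnetic vertex models associated with quantum affine algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integrable ferromagnetic spin chain on the infinite lattice attached to a fundamental module $W_r$ of a quantum affine algebra. For every affine type other than $A^{(2)}_{2n}$, every node $r$ and every $0<q<1$, we determine all bound states and prove asymptotic completeness. The bound states are strings. Their internal states form tensor products of Kirillov–Reshetikhin modules of the smaller quantum affine algebra obtained by deleting $r$. The scattering operator is a product of two-body factors, each an $R$-matrix of the smaller algebra times an explicit phase.

## 1. Introduction

### 1.1. Background

The soliton cellular automata built from crystal bases are $q=0$ limits of ferromagnetic vertex models on an infinite lattice. For the vector representations of the nonexceptional algebras, Hatayama, Kuniba, Okado, Takagi and Yamada [HKOTY] proved that solitons of different lengths scatter by the combinatorial $R$ of the algebra of rank one less. Their theorem concerns $q=0$, and states that consist of solitons from the start.

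For the vertex models themselves, the nested Bethe ansatz and the string hypothesis (see [Y, S, OW]) suggest a complete picture.

- The only bound states are strings, and they carry modules of a smaller algebra.
- Every state breaks up into such bound states.
- These scatter by the $R$-matrices of the smaller algebra.

The difficulty is to show that no state is missing. In general the number of excited sites is not conserved, and the $R$-matrices have further poles that might produce further bound states.

In rank one the picture is known. Hepp [Hep] constructed wave operators for the Heisenberg ferromagnet, and Babbitt and Thomas [BT] proved completeness for the chain. For the XXZ chain see [BG, BCPS]. In type $A$, Borodin and Wheeler [BW] obtained a Plancherel theory for coloured vertex models in terms of contour integrals. Inoue, Kuniba and Okado [IKO] quantized the automata of types $A$ and $D$ and observed that the time evolution preserves an inner product. For general Lie algebras, Gerrard [G] developed the algebraic side of nesting by deletion of a node. We know of no earlier classification of bound states, or proof of asymptotic completeness, for these chains outside type $A$.

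Theorems 2.4 and 2.5 establish all three statements, for $0<q<1$ and for every fundamental module of every affine type except $A^{(2)}_{2n}$. The proof is uniform, and the only explicit $R$-matrix it uses is the six-vertex one.

### 1.2. $A^{(1)}_n$ case

We explain the idea for $V=\mathbb C^{n+1}$, with basis $v_1,\dots,v_{n+1}$ and vacuum $\cdots\otimes v_1\otimes v_1\otimes\cdots$. The Hamiltonian is $H=\sum_i h_{i,i+1}$. Here $h$ kills $v_a\otimes v_a$, and for $a<b$ it acts on the span of $v_b\otimes v_a$ and $v_a\otimes v_b$ by
$$\frac1{1-q^2}\begin{pmatrix}q^2&-q\\-q&1\end{pmatrix}.\tag{1.1}$$
Our theorems say that a bound state of $l$ magnons carries the $l$-th symmetric tensor representation of $U'_q(A^{(1)}_{n-1})$, and that the scattering states of these particles fill the Hilbert space.

The states containing only $v_1$ and $v_2$ form a copy $\mathcal K$ of the XXZ chain. Sending the other fundamental modules through the chain gives operators that commute with $H$. They are quantum versions of the operator $T_\natural$ of [HKOTY], which Takagi [T] later used to separate colour from dynamics at $q=0$. The main step is to show that they generate the whole space from $\mathcal K$.

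Take $n=2$. If generation failed, some state outside $\mathcal K$ would let the top vector of $W_2$ pass any number of times without exciting it. These passages carry away a part of the state, of weight $-\gamma_1\alpha_1-\gamma_2\alpha_2\neq0$. Viewed inside the original chain, this part is killed by $e_2$, which forces $2\gamma_2\le\gamma_1$. Viewed inside the chain formed by the copies of $W_2$, it must satisfy $2\gamma_1\le\gamma_2$. This is impossible. In general the contradiction comes from the positivity of the finite Cartan matrix.

### 1.3. Plan of the paper

Section 2 defines the models and states the theorems, and Section 3 proves them. Section 4 gives examples and Section 5 discusses the scope of the results. Appendix A states the facts we use about fundamental modules. Appendix B treats the smaller algebra.

## 2. Ferromagnetic vertex models

### 2.1. States and time evolutions

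Let $\mathfrak g\ne A^{(2)}_{2n}$ be an affine algebra with nodes $\{0\}\cup I_0$, and let $0<q<1$. The fundamental module $W_a$ ($a\in I_0$) is a Hilbert space with a unit vector $u_a$ of top weight $\varpi_a$. Its twist by a spectral parameter is $W_a(z)$. The normalized $R$-matrix
$$R_{ab}(z/z'):W_a(z)\otimes W_b(z')\to W_b(z')\otimes W_a(z)$$
is holomorphic on the closed unit disc and unitary on the circle (Appendix A). It is therefore a contraction in the disc.

For tensor products $E,F$ of such modules, $u_E$ denotes the top vector and $R_{E,F}:E\otimes F\to F\otimes E$ the product of $R$-matrices. The *depth* of a weight vector is the top weight minus its weight, an element of $\sum_{i\in I_0}\mathbb Z_{\ge0}\alpha_i$. Given $A\subset I_0$, the *load* is the sum of the coefficients of the $\alpha_a$, $a\in A$, in the depth. Let $E^k$ be the subspace of load $k$, and put $E^+=\bigoplus_{k>0}E^k$.

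Borrowing the term of [TM], we call $E=W_{a_1}(z_1)\otimes\dots\otimes W_{a_k}(z_k)$ a *carrier* if all $|z_i|<1$ or all $|z_i|=1$. In the second case the carrier is *unitary*. The first lemma says that a carrier unloads in the vacuum. A similar property of Markov chains is studied in [KM].

**Lemma 2.1.** *Let $A\neq\emptyset$, $Y=\bigotimes_{a\in A}W_a$, and let $E$ be a carrier. Define $C\in\operatorname{End}E$ by letting $u_Y\otimes Cx$ be the component of $R_{E,Y}(x\otimes u_Y)$ in $u_Y\otimes E$.*

1. *$R_{E,Y}(x\otimes u_Y)=u_Y\otimes x$ for $x\in E^0$.*
2. *The spectral radius of $C$ on $E^+$ is less than $1$.*
3. *For $x\in E$, the component of $R_{E,Y^{\otimes L}}(x\otimes u_Y^{\otimes L})$ in $Y^{\otimes L}\otimes E^+$ tends to $0$ as $L\to\infty$.*

*Proof.* Take any $z_i$ in the closed disc and replace them by $tz_i$. Then $C(t)$ is a holomorphic family of contractions on $|t|\le1$. By (A3), $C(0)$ acts at depth $\beta$ as $q^{(\beta,\operatorname{wt}u_Y)}$. The maximum principle gives $C(t)=1$ on $E^0$, and $\|C(t)|_{E^+}\|<1$ for $|t|<1$. Since $R_{E,Y}$ is a contraction, (1) follows. So does (2) when all $|z_i|<1$.

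Next, (2) implies (3). Each factor $Y$ left in a state orthogonal to $u_Y$ takes at least one unit of load from the carrier. So the number of such factors is bounded, and there are polynomially many choices for their positions. Between them the carrier is multiplied by powers of $C|_{E^+}$, so each choice contributes an exponentially small vector.

It remains to prove (2) for unitary $E$. Suppose $Cx=\lambda x$ with $x\in E^+$ and $|\lambda|=1$. Then the unitary $R_{E,Y^{\otimes L}}$ sends $x\otimes u_Y^{\otimes L}$ to $\lambda^Lu_Y^{\otimes L}\otimes x$. Send the top vector of $F=E(t)$, $|t|<1$, through both vectors. By the Yang–Baxter equation, the two components in which it leaves in $F^+$ have equal norms. The first tends to $0$ by (3). By (1), the second has the norm of the component of $R_{F,E}(u_F\otimes x)$ in $E\otimes F^+$. So this component is zero.

Now let $t\to1$. We have $R_{E,E}=1$, because by (A2) a transposition of two equal factors is conjugate to $R_{aa}(1)=1$. Hence $x=0$. ∎

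Fix $r\in I_0$ and put
$$V=W_r,\qquad u=u_r,\qquad p=q_r,\qquad d=d_r,\qquad J=I_0\setminus\{r\}.$$
Here $d=1$ unless $\mathfrak g$ is twisted and $\alpha_r$ is long, in which case $d$ is the order of the twist. From now on the load refers to $A=\{r\}$ unless we say otherwise. Thus $V^0=\mathbb Cu$.

Choose an orthonormal weight basis of $V$ containing $u$. The space of states $\mathcal H$ has as orthonormal basis the words indexed by $\mathbb Z$ in which almost all letters are $u$. Finite combinations of words are called *finite* vectors. We have $\mathcal H=\bigoplus_N\mathcal H_N$, where $N$ is the total load. A letter of load $k$ counts as $k$ *magnons*, so a word in $\mathcal H_N$ has magnon positions $n=(n_1\le\dots\le n_N)$.

**Lemma 2.2.** *Let $E$ be a carrier. Place $x\in E^0$ to the left of the support of a finite vector $\psi$, and move it to the right by $R$-matrices. The resulting vectors converge, and the limit defines a contraction*
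$$\mathcal T_E:E^0\otimes\mathcal H_N\to\mathcal H_N\otimes E^0,$$
*which is unitary if $E$ is. Its block from positions $n$ to positions $n'$ vanishes unless all $n_i'\ge n_i$, and has norm at most*
$$c\,e^{-c'\max_i(n_i'-n_i)},\tag{2.1}$$
*where $c,c'>0$ depend only on $E$ and $N$.*

*Proof.* Beyond the support of $\psi$, the component with unloaded carrier no longer changes and the rest tends to zero, by Lemma 2.1. So the limit exists. For unitary $E$ it is an isometry. Its adjoint moves the carrier to the left, and is an isometry by the same argument with $C^*$ in place of $C$.

Just after site $y$ the carrier has load $\#\{i:n_i\le y\}-\#\{i:n'_i\le y\}$. This is nonnegative, and it is positive for $n_i\le y<n_i'$. At all but $2N$ sites the carrier is multiplied by $C$. Hence (2.1) follows from Lemma 2.1(2). ∎

The matrix elements of $\mathcal T_E$ in an orthonormal weight basis of $E^0$ are operators on $\mathcal H_N$, which we call its *entries*. By (2.1) they send finite vectors to vectors with summable coefficients. By (2.1) and Schur's test, $\mathcal T_E$ is the norm limit of its truncations $\mathcal T^D_E$ to blocks with $\max_i(n_i'-n_i)\le D$.

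### 2.2. Conservation laws

The transfer matrix is $T(z)=\mathcal T_{V(z)}$. For $E=V(z)$ the estimate (2.1) holds uniformly for $z$ near the closed disc, so $T(z)$ is holomorphic there. Since $R_{rr}(1)=1$, the operator $T(1)$ is the translation to the right, and
$$H:=T(1)^{-1}T'(1)=\sum_{i\in\mathbb Z}h_{i,i+1},\qquad h=R'_{rr}(1).$$
The matrix $h$ is Hermitian and nonnegative, because $R_{rr}$ is unitary on the circle and contractive inside. It kills $u\otimes u$. Thus $H$ is the ferromagnetic Hamiltonian, and it is bounded on each $\mathcal H_N$.

**Proposition 2.3.** *For a unitary carrier $E$ and $|z|=1$, the entries of $\mathcal T_E$ commute with $T(z)$.*

*Proof.* The finite products of $R$-matrices are contractions and converge strongly, so $\mathcal T_{E\otimes E'}=(\mathcal T_E\otimes1)(1\otimes\mathcal T_{E'})$. By the Yang–Baxter equation, $R_{E,V(z)}$ intertwines $\mathcal T_{E\otimes V(z)}$ and $\mathcal T_{V(z)\otimes E}$. On $E^0\otimes u$ it is the flip, by Lemma 2.1(1). ∎

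The unitaries $T(z)$, $|z|=1$, therefore generate a commutative von Neumann algebra $\mathcal Z$ on $\mathcal H_N$. By Cauchy's formula it contains $T(z)$ for $|z|<1$. It also contains $H$.

Let $\mathcal B$ be the free algebra with one generator for each entry of $\mathcal T_{W_j(z)}$, where $j\in J$ and $z$ is a root of unity. It acts on $\mathcal H_N$ and commutes with $\mathcal Z$. It acts on tensor products of its modules by sending the carrier through the factors from left to right.

### 2.3. Solitons

Let $U_J$ be the tensor product of the quantum affine algebras attached to the connected components of $J$. The spaces $X_j=W_j^0$ ($j\in J$) and $V^1$ are simple $U_J$-modules (Appendix B). For $l\ge1$, let $M_l$ be the simple subquotient of
$$V^1(p^{l/d})\otimes V^1(p^{(l-2)/d})\otimes\dots\otimes V^1(p^{(2-l)/d})\tag{2.2}$$
that contains the top vector. It is a tensor product of Kirillov–Reshetikhin modules, listed in Appendix B.

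Put
$$b_l(y)=\frac{p^l-y}{1-p^ly},\qquad b_0=1.$$
A *soliton label* is a pair $\pi=(l,\theta)$ with $l\ge1$ and $0<\theta<2\pi$. Its module is $M_\pi=M_l(e^{i\theta/d})$. Its momentum $k$, energy $\epsilon$ and velocity $v$ are given by
$$e^{ik}=b_l(e^{i\theta}),\qquad \epsilon(\pi)=d\,\frac{1+p^{2l}-2p^l\cos k}{1-p^{2l}},\qquad v(\pi)=\frac{\partial\epsilon}{\partial k}.$$
The map $\theta\mapsto k$ is a diffeomorphism of the circle, with derivative $(1-p^{2l})/|1-p^le^{i\theta}|^2=\epsilon/d$.

Call $\psi\in\mathcal H_l$ a *bound state* if the component of $e^{-itH}\psi$ with $n_l-n_1>D$ tends to zero as $D\to\infty$, uniformly in $t$. Let $\mathcal S_l$ be the space of bound states.

**Theorem 2.4.** *There are an inner product on $M_l$ and a unitary identification*
$$\mathcal S_l\cong L^2\bigl((0,2\pi),\tfrac{d\theta}{2\pi};M_l\bigr)$$
*under which $T(z)$ acts as $b_l(z^de^{-i\theta})$, $H$ acts as $\epsilon(\pi)$, and the generators of $\mathcal B$ act as the entries of the normalized $R$-matrices $R_{X_j(z),M_\pi}$ of $U_J$.*

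### 2.4. Scattering of solitons

On $\bigoplus_{l_1+\dots+l_m=N}\mathcal S_{l_1}\otimes\dots\otimes\mathcal S_{l_m}$, let $H_0$ be the sum of the Hamiltonians of the factors. A vector in this space is a function $G$ of $\boldsymbol\pi=(\pi_1,\dots,\pi_m)$ with values in
$$M_{\boldsymbol\pi}=M_{\pi_1}\otimes\dots\otimes M_{\pi_m}.$$
The incoming space $\mathcal F_N^-$ consists of the functions supported on $v(\pi_1)>\dots>v(\pi_m)$. The outgoing space $\mathcal F^+_N$ is defined by the opposite inequalities.

Define a partial isometry $\star:\mathcal H_{l_1}\otimes\dots\otimes\mathcal H_{l_m}\to\mathcal H_N$ on words as follows. If the support of each word lies strictly to the left of the support of the next, write them all on one chain. Otherwise the result is $0$.

For $\pi=(l,\theta)$ and $\pi'=(l',\theta')$ put
$$\sigma(\pi,\pi')=\prod_{j=1}^{\min(l,l')}b_{|l-l'|+2j-2}(y)\,b_{|l-l'|+2j}(y),\qquad y=e^{i(\theta'-\theta)}.\tag{2.3}$$

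**Theorem 2.5.** *Let $N\ge1$.*

1. *The strong limits*
$$\Omega^\pm=\lim_{t\to\pm\infty}e^{itH}\star e^{-itH_0}:\mathcal F^\pm_N\to\mathcal H_N$$
*exist and are unitary. They transform multiplication by*
$$\lambda_z(\boldsymbol\pi)=\prod_{a=1}^mb_{l_a}(z^de^{-i\theta_a})$$
*into $T(z)$.*
2. *The scattering operator $S=(\Omega^+)^{-1}\Omega^-$ is given almost everywhere by*
$$(SG)(\pi_m,\dots,\pi_1)=\prod_{a<b}\sigma(\pi_a,\pi_b)\cdot R_{\boldsymbol\pi}\,G(\pi_1,\dots,\pi_m).$$
*Here $R_{\boldsymbol\pi}$ is the product of the $m(m-1)/2$ normalized $R$-matrices $R_{M_{\pi_a},M_{\pi_b}}$ of $U_J$ that reverses the order of the factors.*

Let $\mathcal D_N$ be the set of tuples $\boldsymbol\pi$ with $\sum l_a=N$, distinct $\theta_a$ and strictly decreasing velocities. The following is immediate from the theorems.

**Corollary 2.6.** *The transfer matrices have the spectral decomposition*
$$\mathcal H_N\cong\int^\oplus_{\mathcal D_N}M_{\boldsymbol\pi}\,d\boldsymbol\theta,\qquad T(z)=\lambda_z(\boldsymbol\pi).$$
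*In particular $U_J$ acts on $\mathcal H$ and commutes with all $T(z)$. On the orthogonal complement of the vacuum, the spectrum of $H$ is purely absolutely continuous and its minimum is $d(1-p)/(1+p)$.*

## 3. Proof of Theorems 2.4 and 2.5

### 3.1. Preliminaries

**Lemma 3.1.** *Let $x$ have depth $\beta$ in a tensor product of the modules $W_a$, and let $i\in I_0$. Then $\|e_ix\|\le c_\beta\|x\|$, with $c_\beta$ independent of the tensor product. If $(\alpha_i,\operatorname{wt}x)<0$, then $\|e_ix\|\ge\|x\|$.*

*Proof.* Decompose orthogonally into irreducible modules over $e_i,f_i,K_i$. At $k$ steps below the top of the module of dimension $s+1$, the operator $e_i^*e_i$ equals
$$(1+q_i^{-2}+\dots+q_i^{-2(k-1)})(1+q_i^2+\dots+q_i^{2(s-k)}).$$
Here $k$ is at most the coefficient of $\alpha_i$ in $\beta$, and $k\ge1$ if the weight is negative. ∎

For $j\in J$ we have $e_ju=0$ and $K_ju=u$. So $e_j$ acts on $\mathcal H$, it is bounded at each depth, and every $\mathcal T_E$ intertwines it.

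**Lemma 3.2.** *Let $\mathcal P_l\subset\mathcal H_l$ be closed translation invariant subspaces on which $H$ is the function $\epsilon$ of the momentum $k$, where $T(1)=e^{-ik}$. Let $G\in\mathcal P_{l_1}\otimes\dots\otimes\mathcal P_{l_m}$ be a unit vector supported on $v_1>\dots>v_m$.*

*In the state $e^{-itH_0}G$, the law of the diameters of the $m$ clusters does not depend on $t$. For each $D$, with probability tending to $1$ as $t\to-\infty$, the clusters stand in the order $1,\dots,m$ with gaps greater than $D$. As $t\to+\infty$ the same holds with the opposite order.*

*Proof.* Describe a word by $n_1$ and by the configuration seen from $n_1$, and take the Fourier transform in $n_1$. The evolution is multiplication by the scalar $e^{-it\epsilon}$. It preserves the law of the relative configuration and changes $n_1=i\partial_k$ into $n_1+tv$. So the positions divided by $t$ converge jointly in law to the velocities. ∎

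Consequently $\|\star e^{-itH_0}G\|\to\|G\|$ as $t\to-\infty$. The vectors belonging to different $(l_1,\dots,l_m)$ become orthogonal, because their large gaps occur at different places in the sequence $n$.

### 3.2. Reduction to the six-vertex sector

Let $\mathcal K_N\subset\mathcal H_N$ be the subspace of depth $N\alpha_r$.

**Proposition 3.3.** *$\mathcal B\mathcal K_N$ is dense in $\mathcal H_N$.*

*Proof.* Suppose not. The orthogonal complement is graded by depth and stable under the adjoints of $\mathcal B$. Take a unit vector $\psi$ in it whose depth $\beta$ has minimal height. Then $\beta\notin\mathbb Z\alpha_r$.

*Step 1: $\psi$ does not excite the carriers.* Let $Y=\bigotimes_{j\in J}W_j$ and $Z=Y^{\otimes L}$. If the carrier in $\mathcal T_Z^*(\psi\otimes u_Z)$ left with nonzero depth, the complement would contain a vector of smaller height. Hence
$$\mathcal T_Z^*(\psi\otimes u_Z)=u_Z\otimes\psi_L,\qquad\|\psi_L\|=1.\tag{3.1}$$
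Applying $e_j$, $j\in J$, gives $\|e_j\psi\|=q_j^L\|e_j\psi_L\|\le c_\beta q_j^L$ for every $L$. So $e_j\psi=0$, and therefore $e_j\psi_L=0$.

*Step 2: approximation.* Let $\varepsilon>0$. The constants in $O(\varepsilon)$ below depend only on $\beta$, $\mathfrak g$ and $q$. Choose a finite interval $\Gamma$ and $\phi\in V^{\otimes\Gamma}$ of depth $\beta$ with $\|\phi-\psi\|<\varepsilon$. Since $e_r(u\otimes\phi)=p\,u\otimes e_r\phi$, we can extend $\Gamma$ to the left until $\|e_r\phi\|<\varepsilon$. Put
$$\Psi=R_{V^{\otimes\Gamma},Z}(\phi\otimes u_Z)=\sum_{0\le\gamma\le\beta}\Psi_\gamma\ \in Z\otimes V^{\otimes\Gamma},$$
where $\Psi_\gamma$ has depth $\gamma$ in $Z$ and depth $\beta-\gamma$ in $V^{\otimes\Gamma}$. As $R$ is a unitary intertwiner,
$$\|\Psi\|>1-\varepsilon,\qquad\|e_r\Psi\|<\varepsilon.\tag{3.2}$$
Call $\gamma$ *full* if $\beta-\gamma\in\mathbb Z\alpha_r$. A full $\gamma$ is nonzero. Apply Lemma 2.1(3) with $A=J$ and with $V^{\otimes\Gamma}$ as the carrier. It lets us fix $L$ so large that $\|\Psi_\gamma\|<\varepsilon$ whenever $\gamma$ is not full.

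*Step 3: the nodes in $J$.* Split the chain into the sites to the left of $\Gamma$ and the remaining sites. Let $Q_\gamma$ project onto depth $\beta-\gamma$ in the second part. The vector $\mathcal T_Z^*(\phi\otimes u_Z)$ is obtained from $\Psi$ by moving $Z$ further to the left, which is isometric and does not touch the second part. By (3.1),
$$\bigl|\,\|Q_\gamma\psi_L\|-\|\Psi_\gamma\|\,\bigr|<\varepsilon.$$
With respect to this splitting, $e_j=e_j\otimes1+K_j\otimes e_j$. The second term kills $Q_\gamma\psi_L$ when $\gamma$ is full. So $e_j\psi_L=0$ and Lemma 3.1 give
$$\sum_{\gamma\text{ full}}(e_j\otimes1)Q_\gamma\psi_L=O(\varepsilon).$$
The summands are orthogonal, and $Q_\gamma\psi_L$ has depth $\gamma$ in the first part. The lower bound in Lemma 3.1 now shows that $\Psi_\gamma=O(\varepsilon)$ if $(\alpha_j,\gamma)>0$ for some $j\in J$.

*Step 4: the node $r$.* Let $\gamma$ be full, with $(\alpha_j,\gamma)\le0$ for all $j\in J$. Since $(\gamma,\gamma)>0$, we have $(\alpha_r,\gamma)>0$. The weight of $u_Z$ is orthogonal to $\alpha_r$, so $\|(e_r\otimes1)\Psi_\gamma\|\ge\|\Psi_\gamma\|$. The component of $e_r\Psi$ with depth $\gamma-\alpha_r$ in $Z$ is
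$$(e_r\otimes1)\Psi_\gamma+(K_r\otimes e_r)\Psi_{\gamma-\alpha_r}.$$
By (3.2) and Lemma 3.1, $\|\Psi_\gamma\|\le\varepsilon+c\|\Psi_{\gamma-\alpha_r}\|$, with $c$ independent of $\Gamma$ and $L$.

Induction on the height now gives $\Psi_\gamma=O(\varepsilon)$ for every $\gamma$. This contradicts $\|\Psi\|>1-\varepsilon$. ∎

### 3.3. The six-vertex sector

The Plancherel formula in this subsection is that of the XXZ chain [BG, BCPS]. We give a short proof, since we also need its time dependent form and its compatibility with $\mathcal B$.

Put $u'=f_ru$. The space $\mathcal K_N$ has the orthonormal basis $|n\rangle$, $n_1<\dots<n_N$, in which the letter $u'$ stands at the sites $n_i$. By Lemma B.1 for the subset $\{r\}$, the restriction of $R_{rr}(z)$ to the letters $u,u'$ is the six-vertex $R$-matrix. It fixes $u\otimes u$ and $u'\otimes u'$, and on the span of $u'\otimes u$ and $u\otimes u'$ it is
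$$\frac1{1-p^2y}\begin{pmatrix}1-p^2&p(1-y)\\p(1-y)&(1-p^2)y\end{pmatrix},\qquad y=z^d.\tag{3.3}$$

**Bethe functionals.** A superscript $\ge0$ will denote states supported on the nonnegative sites. Let $F=V(\zeta_1)\otimes\dots\otimes V(\zeta_N)$ with $|\zeta_i|>1$, and put $w_i=p\zeta_i^{-d}$. Move $u_F$ from the far right to the left of site $0$, and take the component in which the chain is left in the vacuum. This defines a contraction $\Phi_F:\mathcal H^{\ge0}\to F$.

Let $\Phi_{\mathbf w}(\psi)$ be the coefficient of $u'^{\otimes N}$ in $\Phi_F\psi$. It depends only on the component of $\psi$ in $\mathcal K_N$. Its value on $|n\rangle$ is the standard six-vertex Bethe wave function ([KBI]; see also [Bo]):
$$\Phi_{\mathbf w}(n)=\sum_{\tau\in\mathfrak S_N}\prod_{i<j}\kappa(w_{\tau i},w_{\tau j})\prod_i\frac{(1-p^2)\,b_1(w_{\tau i})^{n_i}}{1-pw_{\tau i}},\qquad\kappa(w,w')=\frac{w-p^2w'}{p(w-w')}.\tag{3.4}$$
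We use (3.4) as the definition for other $\mathbf w$ and for negative positions.

On $\mathcal H^{\ge0}$ the limit $\mathcal T_E(x\otimes\psi)$ makes sense for every $x\in E$, if $x$ starts just to the left of site $0$.

**Lemma 3.4.** *Let $P$ project $F\otimes E$ onto $F\otimes E^0$. For $x\in E$ and finite $\psi\in\mathcal H^{\ge0}$,*
$$(\Phi_F\otimes1)\mathcal T_E(x\otimes\psi)=P\,R_{E,F}(x\otimes\Phi_F\psi).$$

*Proof.* Reverse the three factors of $E\otimes V^{\otimes L}\otimes F$ in the two ways allowed by the Yang–Baxter equation. Apply both to $x\otimes\psi\otimes u_F$, and take the component in $F\otimes u^{\otimes L}\otimes E^0$.

If $E$ crosses the chain first, it is unloaded in the limit $L\to\infty$, and then crosses $u_F$ by the flip. This gives the left side. If $E$ crosses the chain last, that crossing has total load $0$ and is the flip. This gives the right side. ∎

We draw three consequences, for finite $\psi\in\mathcal K_N^{\ge0}$. First, $E=V(z)$ and (3.3) give
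$$\Phi_{\mathbf w}(T(z)\psi)=\prod_ib_1(z^dw_i)\,\Phi_{\mathbf w}(\psi).\tag{3.5}$$

Second, let $E$ be a product of modules $W_j(z)$, $j\in J$, and let $x\in E^0$. Each factor of $F$ enters and leaves with load $1$. By conservation of load, every factor of $E$ has load $0$ and every factor of $F$ has load $1$ at every crossing. By Lemma B.2, each crossing is a normalized $R$-matrix of $U_J$. Hence
$$\Phi_{\mathbf w}(a\psi)=\chi_{\boldsymbol\zeta}(a)\,\Phi_{\mathbf w}(\psi)\qquad(a\in\mathcal B),\tag{3.6}$$
where $\chi_{\boldsymbol\zeta}(a)$ is the diagonal matrix element of $a$ at the top vector of $\bigotimes_iV^1(\zeta_i)$.

Third, put $\Xi_{\mathbf w'}=\sum_{n_1\ge0}\Phi_{\mathbf w'}(n)|n\rangle$, a vector holomorphic in $|w_i'|<p$. The matrix (3.3) is symmetric, so $\Xi_{\mathbf w'}$ is the state obtained when the carrier $\bigotimes_iV(1/\zeta_i')$ unloads $u'^{\otimes N}$ into the vacuum. By Lemma 3.4,
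$$\Phi_{\mathbf w}(\Xi_{\mathbf w'})\text{ is a rational function of the products }w_iw_j',\text{ regular at }0.\tag{3.7}$$
Write $(p^2;p^2)_N=\prod_{i=1}^N(1-p^{2i})$. By (3.4), the coefficients of $\Xi_0$ are $(p^2;p^2)_N\,p^{\sum n_i-N(N-1)/2}$. Then (3.7) gives
$$\Phi_{\mathbf w}(\Xi_0)=\Phi_0(\Xi_0)=\|\Xi_0\|^2=(p^2;p^2)_N.\tag{3.8}$$

**Strings.** To $\pi=(l,\theta)$ we attach $x=e^{-i\theta}$ and the string
$$w_i=xp^{2i-l-1},\qquad\zeta_i=e^{i\theta/d}p^{(l+2-2i)/d}\qquad(1\le i\le l).$$
Since $\kappa(p^2w,w)=0$, only $\tau=1$ contributes to (3.4). We get
$$\Phi_\pi(n)=\frac{p^{-l(l-1)/2}(p^2;p^2)_l}{\prod_{i=1}^l(1-xp^{2i-l})}\ \rho_0^{n_1}\prod_{i=1}^{l-1}\rho_i^{n_{i+1}-n_i},\qquad\rho_i=\frac{p^{l-i}-xp^i}{1-xp^l}.\tag{3.9}$$
Here $\rho_0=e^{-ik}$, and $1-|\rho_i|^2=(1-p^{2i})(1-p^{2l-2i})/|1-xp^l|^2$. Summing geometric series gives
$$\sum_{n:\,n_1=0}|\Phi_\pi(n)|^2=(1-p^{2l})\frac{\partial k}{\partial\theta}.$$
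By Parseval's formula, the map
$$\jmath_l\,g=(1-p^{2l})^{-1/2}\int g(\theta)\,\overline{\Phi_{(l,\theta)}}\,\frac{d\theta}{2\pi}$$
is an isometry from $L^2(d\theta/2\pi)$ into $\mathcal K_l$.

For $\boldsymbol\pi\in\mathcal D_N$ let $\mathbf w$ be the union of its strings. Then (3.4) becomes
$$\Phi_{\boldsymbol\pi}(n)=\sum_s\kappa_s(\boldsymbol\pi)\prod_{a=1}^m\Phi_{\pi_a}(n^{s,a}).\tag{3.10}$$
Here $s$ runs over the ways of splitting $n$ into subsequences $n^{s,a}$ of lengths $l_a$. The coefficient $\kappa_s$ is the product of the factors $\kappa$ between different strings, and is continuous on $\mathcal D_N$. Let $\kappa_-$ and $\kappa_+$ belong to the splittings into consecutive blocks in the orders $1,\dots,m$ and $m,\dots,1$. These products telescope. With $c_a=p^{l_a}x_a$ we find
$$|\kappa_\pm|=\prod_{a<b}\frac{|1-c_a\bar c_b|}{|c_a-c_b|},\qquad\frac{\kappa_-}{\kappa_+}=\prod_{a<b}\sigma(\pi_a,\pi_b).\tag{3.11}$$

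**Lemma 3.5.** *The identities (3.5), (3.6) and (3.8) hold at every $\boldsymbol\pi\in\mathcal D_N$, provided in (3.6) that $\chi_{\boldsymbol\zeta}(a)$ is regular there. The factor in (3.5) equals $\lambda_z(\boldsymbol\pi)$.*

*Proof.* Replace each $x_a$ by $tx_a$. The $\kappa_s$ do not change, and $|\rho_i|\le1$ for $|t|\le1$. So (3.10) is bounded, uniformly for $n_1\ge0$ and for $t$ in the closed disc near $[0,1]$. All vectors in the three identities have summable coefficients. After clearing denominators, both sides are therefore analytic for $0<t<1$ and continuous at $t=1$. They agree for small $t$. The last assertion is a telescoping product. ∎

By translation, and by differentiating at $z=1$, we obtain for every finite $\psi\in\mathcal K_N$
$$\Phi_{\boldsymbol\pi}(T(z)\psi)=\lambda_z(\boldsymbol\pi)\Phi_{\boldsymbol\pi}(\psi),\qquad\Phi_{\boldsymbol\pi}(H\psi)=\sum_a\epsilon(\pi_a)\,\Phi_{\boldsymbol\pi}(\psi).\tag{3.12}$$
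In particular Lemma 3.2 applies to the ranges of the $\jmath_l$.

Define a measure on $\mathcal D_N$ by
$$d\mu=\frac1{|\kappa_-|^2}\prod_a\frac{d\theta_a}{2\pi(1-p^{2l_a})}=\det\Bigl(\frac1{1-c_a\bar c_b}\Bigr)\prod_a\frac{d\theta_a}{2\pi}.$$
The second equality is Cauchy's determinant formula. Write $\jmath$ for the tensor product of the $\jmath_{l_a}$.

**Proposition 3.6.** *The map $\Phi^\dagger g=\int g\,\overline{\Phi_{\boldsymbol\pi}}\,d\mu$ extends to a unitary $L^2(\mathcal D_N,\mu)\to\mathcal K_N$ that transforms $\lambda_z$ into $T(z)$. Put $G_\pm=g\,\kappa_\pm^{-1}\prod_a(1-p^{2l_a})^{-1/2}$. Then*
$$\|e^{-itH}\Phi^\dagger g-\star\, e^{-itH_0}\jmath\,G_\pm\|\to0\qquad(t\to\pm\infty),\tag{3.13}$$
*where for $G_+$ the tensor factors are taken in the reverse order.*

*Proof. Step 1: isometry.* Let $g$ have compact support and fixed $(l_1,\dots,l_m)$. By (3.10),
$$\Phi^\dagger g=\sum_s\star_s\,\jmath\,G_s,\qquad G_s=g\,\bar\kappa_s\,|\kappa_-|^{-2}\prod_a(1-p^{2l_a})^{-1/2}.$$
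Here the partial isometry $\star_s$ keeps the configurations interlaced according to $s$ and writes them on one chain. So $\Phi^\dagger$ is bounded on functions with a given compact support. By (3.12), applying $e^{-itH}$ multiplies $g$ by $e^{-it\sum\epsilon(\pi_a)}$.

By Lemma 3.2 only one term $s$ survives as $t\to-\infty$, and only one as $t\to+\infty$. This proves (3.13). Since $\|G_-\|=\|g\|$, the remark after Lemma 3.2 shows that $\Phi^\dagger$ is an isometry. Its adjoint $\Phi$ is given on summable vectors by $\Phi_{\boldsymbol\pi}$. By (3.12) it intertwines $\lambda_z$ and $T(z)$, so its range $\mathcal K'$ is stable under $\mathcal Z$.

*Step 2: $\Xi_0\in\mathcal K'$.* The Cauchy–Binet formula gives
$$\det\Bigl(\frac1{1-c_a\bar c_b}\Bigr)=\sum_{0\le j_1<\dots<j_m}\bigl|\det(c_a^{\,j_b})\bigr|^2.$$
Up to a null set, $\mathcal D_N$ contains exactly one ordering of each set of labels. Integrating over the angles and using Euler's identity, we obtain
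$$\sum_{N\ge0}t^N\mu(\mathcal D_N)=\prod_{j\ge0}\Bigl(1+\sum_{l\ge1}t^lp^{2lj}\Bigr)=\prod_{j\ge0}\frac1{1-tp^{2j}}=\sum_{N\ge0}\frac{t^N}{(p^2;p^2)_N}.$$
By (3.8) and Lemma 3.5, $\|\Phi\,\Xi_0\|^2=(p^2;p^2)_N=\|\Xi_0\|^2$. Hence $\Xi_0\in\mathcal K'$.

*Step 3: the $\Phi_{\mathbf w}$ with small $\mathbf w$ separate $\mathcal K_N^{\ge0}$.* In the variables $\xi_i=b_1(w_i)$,
$$\kappa(w_i,w_j)=\frac{1+\xi_i\xi_j-(p+p^{-1})\xi_i}{\xi_j-\xi_i}.$$
Multiply $\Phi_{\mathbf w}(\psi)$ by $\prod_{i<j}(\xi_j-\xi_i)\prod_i(1-pw_i)/(1-p^2)$. The result is holomorphic for $|\xi_i|<1$. If $\psi\neq0$, its lowest homogeneous part is $\sum\psi(n)\det(\xi_j^{n_i})$, summed over those $n$ in the support of $\psi$ with $\sum n_i$ minimal. This is not zero.

*Step 4: surjectivity.* By Step 3, the Taylor coefficients of $\Xi_{\mathbf w'}$ at $0$ span a dense subspace of $\mathcal K_N^{\ge0}$. By (3.7), $\Phi_{\mathbf w}$ sends each of them to a symmetric polynomial in $\mathbf w$.

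The Taylor coefficients in $z$ of $\prod_ib_1(z^dw_i)$ generate all symmetric polynomials, because
$$\log b_1(y)=\log p+\sum_{j\ge1}(p^j-p^{-j})\,y^j/j.$$
By (3.5), (3.8) and Step 3, each Taylor coefficient of $\Xi_{\mathbf w'}$ is therefore obtained from $\Xi_0$ by applying a polynomial in the Taylor coefficients of $T(z)$. So $\mathcal K'\supset\mathcal K_N^{\ge0}$. Translation invariance gives $\mathcal K'=\mathcal K_N$. ∎

### 3.4. Internal degrees of freedom

The zeros of $z\mapsto\lambda_z(\boldsymbol\pi)$ determine $\boldsymbol\pi\in\mathcal D_N$. So $\mathcal Z$ acts on $\mathcal K_N$ as the whole of $L^\infty(\mathcal D_N,\mu)$. By Propositions 2.3 and 3.3, an element of $\mathcal Z$ that vanishes on $\mathcal K_N$ is zero. The spectral theorem therefore gives
$$\mathcal H_N=\int^\oplus_{\mathcal D_N}\mathcal H(\boldsymbol\pi)\,d\mu,\qquad T(z)=\lambda_z(\boldsymbol\pi).\tag{3.14}$$
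The countably generated algebra $\mathcal B$ acts on almost every fibre. The fibre of $\mathcal K_N$ is spanned by a unit vector $\eta=\eta_{\boldsymbol\pi}$, which we choose so that $\Phi^\dagger g$ is the section $g\eta$.

**Proposition 3.7.** *For almost every $\boldsymbol\pi$, the $\mathcal B$-module $M_{\boldsymbol\pi}$ is simple, and there is a $\mathcal B$-isomorphism $\mathcal H(\boldsymbol\pi)\cong M_{\boldsymbol\pi}$ sending $\eta$ to the top vector.*

*Proof.* Write $M=M_{\boldsymbol\pi}$, with top vector $u_M$ and dual weight vector $u_M^*$. For almost every $\boldsymbol\pi$, the $R$-matrices defining the action of $\mathcal B$ have no poles and $M$ is simple over $U_J$, by (A3). Then $M$ is simple over $\mathcal B$, by Lemma B.3.

The module $M$ is a subquotient of $\bigotimes_iV^1(\zeta_i)$ containing the top vector. So (3.6) and Lemma 3.5, applied to finite vectors and their translates, give almost everywhere
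$$\langle\eta,a\eta\rangle=u_M^*(a\,u_M)\qquad(a\in\mathcal B).\tag{3.15}$$
We may also assume that $\mathcal B\eta$ is dense in $\mathcal H(\boldsymbol\pi)$, by Proposition 3.3, and that the generating matrices $\mathcal T=\mathcal T_{W_j(z)}$ are unitary on this fibre.

Let $\mathcal G=\{a^*\eta:a\in\mathcal B\}$. By density, the vector $a^*\eta$ is determined by the numbers $\langle a^*\eta,b\eta\rangle=u_M^*(ab\,u_M)$, $b\in\mathcal B$. So it depends only on the functional $u_M^*\circ a$, and $\mathcal G$ is finite dimensional.

The isometry $\mathcal T^*$ maps $\mathcal G\otimes X_j$ into $X_j\otimes\mathcal G$, hence onto it. Thus $\mathcal G$ is stable under $\mathcal B$. It contains $\eta$, so $\mathcal G=\mathcal H(\boldsymbol\pi)=\mathcal B\eta$.

Finally, $b\eta=0$ if and only if $u_M^*(ab\,u_M)=0$ for all $a$. As $M$ is simple, this means $b\,u_M=0$. So $b\eta\mapsto b\,u_M$ is the required isomorphism. ∎

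Let $\mathcal S_l'\subset\mathcal H_l$ be the part of (3.14) with $m=1$. For almost every $\theta$, Proposition 3.7 gives an inner product on $M_l$ in which the top vector has norm $1$. It makes $R_{X_j(z),M_l}$ unitary for a dense set of $z$ on the circle, hence on the whole circle.

This property determines the adjoints of the entries, and the entries generate $\operatorname{End}M_l$. So the inner product does not depend on $\theta$. After a constant rescaling, $\mathcal S'_l$ has the description in Theorem 2.4, and $\jmath_lg$ corresponds to $g$ times the top vector.

### 3.5. Wave operators

We first prove Theorem 2.5 with $\mathcal S_l'$ in place of $\mathcal S_l$. Lemma 3.2 applies to these spaces.

Let $a$ be an entry of $\mathcal T_E$ for a unitary carrier $E$. It acts on $\mathcal F^\pm_N$ by sending the carrier through the factors in turn, and it commutes with $H_0$. We claim that
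$$\|(a\star-\star\,a)\,e^{-itH_0}G\|\to0\qquad(t\to\pm\infty,\ G\in\mathcal F_N^\pm).\tag{3.16}$$
Up to an arbitrarily small error in norm, we may replace $\mathcal T_E$ by $\mathcal T_E^D$. If all gaps between clusters exceed $D$, the truncated carrier unloads in each gap, and then crosses the rest of the gap unchanged. On such configurations the two terms in (3.16) agree. By Lemma 3.2 the other configurations are negligible. This proves the claim.

The vectors $G$ for which $\Omega^\pm G$ exists form a closed subspace, on which $\Omega^\pm$ is isometric by Lemma 3.2. By (3.16) and Proposition 2.3, this subspace is stable under $a$, and
$$\Omega^\pm a=a\,\Omega^\pm.\tag{3.17}$$
By (3.13) it contains all functions with values in the line of the top vector. These generate a dense $\mathcal B$-submodule of $\mathcal F_N^\pm$, since almost every fibre is simple. So $\Omega^\pm$ exists everywhere.

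The range of $\Omega^\pm$ is closed and stable under $\mathcal B$, and it contains $\mathcal K_N$ by Proposition 3.6. By Proposition 3.3 it is $\mathcal H_N$. Taking $a=T(z)$ in (3.17) completes the proof of part (1).

By (3.17), $S$ commutes with $\mathcal B$. By (3.13) and (3.11), it multiplies functions with values in the top line by $\kappa_-/\kappa_+=\prod\sigma$. The operator $\prod\sigma\cdot R_{\boldsymbol\pi}$ does the same, and it commutes with $\mathcal B$ on each fibre by the Yang–Baxter equation for $U_J$. So the formula in part (2) holds on a dense subspace. It extends to all $G$ by passing to almost everywhere convergent subsequences.

It remains to show that $\mathcal S_l'=\mathcal S_l$. Lemma 3.2 gives $\mathcal S_l'\subset\mathcal S_l$. A vector $\psi\in\mathcal H_l$ orthogonal to $\mathcal S_l'$ equals $\Omega^-G$, where $G$ has only components with $m\ge2$. The diameter in the state $e^{-itH}\psi$ then tends to infinity in probability as $t\to-\infty$. So $\psi$ is a bound state only if $\psi=0$. Both theorems are proved. ∎

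## 4. Examples

**Example 4.1.** Let $\mathfrak g=A^{(1)}_n$, $n\ge2$, and $r=1$. Take two magnons and put $z=e^{i(\theta-\theta')}$. The $R$-matrix of $U_J$ has eigenvalues $1$ and $-b_2(z)$ on the $q$-symmetric and $q$-antisymmetric tensors, and $\sigma=b_2(z)^{-1}$. So the eigenvalues of $S$ are $b_2(z)^{-1}$ and $-1$.

The second can be checked from (1.1). Two adjacent magnons in an antisymmetric state have bond energy $(1+q^2)/(1-q^2)$, which is the total energy of the two inner bonds when they are apart. They therefore move as free impenetrable particles.

**Example 4.2.** Let $\mathfrak g=D^{(1)}_n$, $n\ge5$, and $r=1$. The lowest weight letter has load $2$, so two magnons can merge on one site. On the symmetric traceless, antisymmetric and trivial components, the two-magnon $S$-matrix has eigenvalues
$$b_2(z)^{-1},\qquad-1,\qquad b_{2n-4}(z).$$
By Theorem 2.4, the pole of the third eigenvalue produces no bound state.

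**Example 4.3.** Let $r=1$ and let $\mathfrak g=\mathfrak g_n$ be one of $A^{(2)}_{2n-1}$, $B^{(1)}_n$, $C^{(1)}_n$, $D^{(1)}_n$, $D^{(2)}_{n+1}$, with $n\ge5$. Then $U_J$ has type $\mathfrak g_{n-1}$, and $M_l$ is the module whose crystal $B_l$ labels the solitons in [HKOTY]. For $l>l'$, with $z=e^{i(\theta-\theta')/d}$, the phase (2.3) tends to $z^{-2dl'}$ as $q\to0$. The exponent agrees with the normalization $2\varsigma l'$ of the energy function in that paper, where $\varsigma=d$.

**Example 4.4.** For $E_8^{(1)}$ and $\dim V=249$, the algebra $U_J$ has type $E_7^{(1)}$, and $M_l$ is the $l$-th Cartan power of the $56$-dimensional module. For $G_2^{(1)}$ and $\dim V=7$, it has type $A_1^{(1)}$, and $\dim M_l=2,4,8,12,18,27,\dots$.

## 5. Discussion

In [HKOTY] it is noted that solitons of equal velocity can travel together as a breather. For the Hamiltonian evolution with $0<q<1$, the velocity depends on $\theta$, and equal velocities occur only on a null set. Theorem 2.4 shows that there are no bound states besides the strings.

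Several cases are not treated here. Type $A^{(2)}_{2n}$ is excluded in Appendix B, and at its short node the rank one model is the Izergin–Korepin model. At $q=1$ the upper bound in Lemma 3.1 fails, and our proof of Proposition 3.3 depends on it. We have not considered local spaces other than fundamental modules. Our results concern the infinite chain, and make no assertion about the roots of the Bethe equations of a finite periodic chain.

## Appendix A. Fundamental modules and the $R$-matrix

Normalize the invariant form so that short roots have square length $2$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$, and for $i\in I_0$ let $d_i$ be the least positive integer such that $d_i\delta-\alpha_i$ is a root. The algebra $U=U_q'(\mathfrak g)$ has the coproduct
$$\Delta e_i=e_i\otimes1+K_i\otimes e_i,\qquad\Delta f_i=f_i\otimes K_i^{-1}+1\otimes f_i.$$
Modules are finite dimensional and of type 1. On $E(z)$ the generators $e_0,f_0$ act as $ze_0,z^{-1}f_0$. An $R$-matrix is *normalized* if it sends the top vector to the top vector. We use the following facts.

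**(A1)** $W_a$ has an inner product with $K_i^*=K_i$ and $e_i^*=q_i^{-1}f_iK_i$. These relations pass to tensor products and to twists with $|z|=1$.

**(A2)** The normalized intertwiners $R_{ab}(z)$ are rational in $z$. They satisfy the Yang–Baxter equation, $R_{ba}(z^{-1})R_{ab}(z)=1$ and $R_{aa}(1)=1$. They have no poles in $|z|\le1$ and are unitary for $|z|=1$.

**(A3)** For simple modules $X,M$ of a quantum affine algebra, $X(z)\otimes M$ is simple for all but countably many $z$, and the normalized $R_{X(z),M}$ is rational in $z$. Its expansion at $z=0$ is a scalar series times the flip composed with the universal $R$-matrix
$$q^{-(\operatorname{wt},\operatorname{wt})}\Bigl(1+\sum_ic_i\,e_i\otimes f_i+\cdots\Bigr),\qquad c_i\ne0.$$
The omitted terms lie in $U^+_\nu\otimes U^-_{-\nu}$ with $\nu$ of height at least $2$. The expansion at $\infty$ has the same form, with $q^{(\operatorname{wt},\operatorname{wt})}$ and $f_i\otimes e_i$. In particular, normalized $R$-matrices are compatible with tensor products and with subquotients containing the top vector.

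For (A3) see [FR, KS]. Facts (A1) and (A2) come from results for indeterminate $q$, and we explain why they hold for every $0<q<1$.

The module $W_a$ has a global basis [K]. In it the contravariant form has a Gram matrix polynomial in $q$ and equal to $1$ at $q=0$ [BN]. The character of the simple fundamental module is the same for all $q$ that are not roots of unity [FM, Her]. So the specialization at $0<q<1$ is simple, and the form is nondegenerate. By continuity it is positive definite.

For indeterminate $q$, the algebraic identities in (A2) hold, and every pole of $R_{ab}$ is a root of unity times a negative power of $q$ ([K, §9]; see [OS] and its references for the denominators). For transcendental $q$ and generic $|z|=1$, the operator $R^*R$ is an endomorphism of a simple module fixing the top vector, so it is $1$. Thus $R_{ab}$ is bounded on the circle uniformly in $q$. Its coefficients therefore have no singularity at any $q\in(0,1)$, and (A2) follows by continuity.

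## Appendix B. The algebra $U_J$

For the moment let $J$ be any subset of $I_0$, and measure the load with $A=I_0\setminus J$. For a connected component $J'$ of $J$, the real roots of $\mathfrak g$ with classical part supported in $J'$ are the real roots of an affine algebra $\mathfrak g_{J'}$. Its extra simple root has the form $\alpha_{0'}=m\delta-\vartheta$, with $m=\min_{j\in J'}d_j$.

Let $U_J$ be the tensor product of the algebras $U'_q(\mathfrak g_{J'})$, with the parameters $q_j$ inherited from $U$. The twist by $z$ multiplies $e_{0'}$ by $z^m$.

We use Lusztig's braid operators $T_i=T'_{i,-1}$ [L]. Let $\omega_j$ be the translation with $\omega_j\alpha_i=\alpha_i-\delta_{ij}d_j\delta$. Up to signs, the elements $T_{\omega_j}^k(e_j)$ and $T_{\omega_j}^k(f_j)$ are the generators of the Drinfeld presentation [Be, D]. (Those papers use the operators conjugate to ours by the anti-automorphism fixing $e_i,f_i$.) Sending Drinfeld generators to Drinfeld generators gives a homomorphism $\iota:U_J\to U$ compatible with twists.

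The next lemma is a form of a familiar triangularity property; compare [CP].

**Lemma B.1.** *For $a\in U_J$, the difference $\Delta\iota(a)-(\iota\otimes\iota)\Delta(a)$ is a sum of terms that strictly lower the load of the first factor and strictly raise that of the second.*

*Proof.* It suffices to treat $e_{0'}$ and $f_{0'}$. The two cases are symmetric, so we take $e_{0'}$.

Choose $j\in J'$ and $w$ in the finite Weyl group of $J'$ with $w\alpha_j=\vartheta$. Put $y=w\omega_js_j$, so that $y\alpha_j=\alpha_{0'}$. In both extended affine Weyl groups $\ell(y)=\ell(w)+\ell(\omega_j)-1$, so $T_y=T_wT_{\omega_j}T_j^{-1}$.

The element $T_{\omega_j}T_j^{-1}(e_j)$ is a Drinfeld generator times a Cartan element. Also $\iota$ commutes with $T_i$ for $i\in J'$, since on integrable modules $T_i$ is conjugation by an operator built from $e_i,f_i,K_i$. As $e_{0'}=T_y(e_j)$ in $U_J$, we get
$$e:=\iota(e_{0'})=\pm T_y(e_j)\in U^+.$$

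By [L, §37.3], $\Delta T_y$ is conjugate to $(T_y\otimes T_y)\Delta$ by an element $1+\cdots$ whose other terms have weights $(-\nu,\nu)$. Here $\nu$ is a sum of positive roots made negative by $y^{-1}$. Hence the terms of $\Delta e$ other than $e\otimes1$ and $K_{\alpha_{0'}}\otimes e$ have weights $(\alpha_{0'}-\nu,\nu)$, with such a $\nu$ and with both weights positive.

Each of these roots is either a finite root of $J'$, or has the form $w(k\delta-\alpha)$ with $\alpha$ a positive finite root involving $\alpha_j$. So the classical part of $\nu$ has nonpositive coefficients outside $J$. If one of them is negative, the term is of the stated kind.

Otherwise $\nu$ is a sum of roots of $\mathfrak g_{J'}$, and its coefficient of $\delta$ is $0$ or $m$. Then $\nu$ or $\alpha_{0'}-\nu$ lies in $\sum_{i\in J}\mathbb Z_{\ge0}\alpha_i$. But $[f_i,e]=0$ for $i\in J$, so both skew derivations with index $i$ kill $e$ [L, 3.1.6]. By coassociativity and [L, 1.2.15], the term vanishes. ∎

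Now return to $J=I_0\setminus\{r\}$.

**Lemma B.2.** *The $U_J$-modules $X_j=W_j^0$ and $V^1$ are simple. The block $X_j(z)\otimes V^1\to V^1\otimes X_j(z)$ of $R_{jr}(z)$ is the normalized $R$-matrix of $U_J$.*

*Proof.* In a simple $U$-module, the lowering Drinfeld generators produce every vector from the top vector, and the raising ones produce the top vector from every nonzero weight vector. For vectors of $X_j$ only indices in $J$ can occur, so $X_j$ is simple.

For vectors of $V^1$ the index $r$ occurs exactly once. It occurs in the step adjacent to $u$, because $V^0=\mathbb Cu$. The space of depth $\alpha_r$ is $\mathbb Cf_ru$, so $V^1$ is simple.

Let $V^{\ge k}=\bigoplus_{i\ge k}V^i$. By Lemma B.1, $X_j(z)\otimes V^1$ is a $U_J$-submodule of $W_j(z)\otimes V$, and $V^1\otimes X_j(z)$ is the quotient of the load $1$ part of $V\otimes W_j(z)$ by $V^0\otimes W_j^1$. On both, $U_J$ acts by its own coproduct. So the block is $U_J$-linear. Applying $f_r$ to $u_j\otimes u\mapsto u\otimes u_j$ shows that it is normalized. ∎

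**Lemma B.3.** *Let $M$ be a simple $U_J$-module. The entries of $R_{X_j(z),M}$, for $j\in J$ and $z$ in any infinite set of regular points, generate $\operatorname{End}M$.*

*Proof.* By rationality, their span contains all coefficients of the expansions at $0$ and $\infty$, also after the scalar series in (A3) are removed. The constant diagonal coefficients are the operators $q^{-(\nu,\operatorname{wt})}$, with $\nu$ a weight of some $X_j$. These generate the projections onto weight spaces.

Every Chevalley generator of $U_J$ acts nontrivially on some $X_j$. So the terms $e_i\otimes f_i$ and $f_i\otimes e_i$ put all $f_i$ and $e_i$ in the algebra. Burnside's theorem finishes the proof. ∎

Finally we list the modules $M_l$. The list is not used in the proofs. In the notation of [FM, Her], the vector $f_ru$ has $\ell$-weight $Y_rA_r^{-1}$, with spectral parameters suppressed. This gives the Drinfeld polynomials of $V^1$, and they multiply in (2.2).

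Each component $J'$ has one node $j$ adjacent to $r$, joined to it by $c$ lines. Write $W^{j,s}$ for the Kirillov–Reshetikhin module of $\mathfrak g_{J'}$ with top weight $s\varpi_j$. With suitable spectral parameters, the factor of $M_l$ belonging to $J'$ is as follows.

| Case | Factor of $M_l$ |
|---|---|
| $c=1$, or $\mathfrak g$ twisted and $\alpha_r$ short | $W^{j,l}$ |
| $c>1$, $\mathfrak g$ untwisted, $\alpha_r$ long | $W^{j,cl}$ |
| $c>1$, $\mathfrak g$ untwisted, $\alpha_r$ short | $\bigotimes_{a=0}^{c-1}W^{j,\lfloor(l+a)/c\rfloor}$ |
| $c>1$, $\mathfrak g$ twisted, $\alpha_r$ long | $\bigotimes_{a=0}^{c-1}W^{j,l}(e^{2\pi ia/c})$ |
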